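\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\DF}{\operatorname{DF}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
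\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\oF}{\overline{\mathcal F}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\LD}{\mathsf L}
\newcommand{\bI}{\mathbf I}
\newcommand{\om}{\omega}

\begin{document}

\title[A local Hitchin--Kobayashi correspondence]{A local Hitchin--Kobayashi correspondence for the coupled K\"ahler--Yang--Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which small deformations of a solution of the coupled K\"ahler--Yang--Mills equations carry a solution. The complex structures of the manifold and of the bundle, the K\"ahler class and the positive coupling constant may all vary. Existence is equivalent to a finite dimensional polystability condition and, for polarised deformations, to $\alpha$-K-polystability. In particular, the sufficient condition of Garcia-Fernandez and Tipler is also necessary. The proof rests on global results that hold for any reductive structure group and any automorphism group: solutions are unique up to automorphisms, and their existence implies properness of the $\alpha$-K-energy and $\alpha$-K-polystability.
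\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold with a K\"ahler class $\kappa$, and let $E\to X$ be a holomorphic principal $G^c$-bundle, where $G^c$ is the complexification of a compact Lie group $G$. The coupled K\"ahler--Yang--Mills (CKYM) equations of \cite{GF,AGG},
\begin{equation}\label{eq:CKYM}
\begin{split}
\Lambda F&=z,\\
S_g-\alpha\Lambda^2\tr F\wedge F&=c,
\end{split}
\end{equation}
are conditions on a K\"ahler form $\om\in\kappa$, with metric $g$, and a reduction $H$ of $E$ to $G$, with Chern curvature $F$. The constants $z$ and $c$ are fixed by the topology and by the coupling constant $\alpha$, which is \emph{positive throughout this paper}. To use these equations in moduli theory one must know which triples $(X,\kappa,E)$ near a given solution carry a solution, and how many they carry.

Garcia-Fernandez and Tipler \cite[Theorem 1]{GT}, extending work of Sz\'ekelyhidi \cite{Sz} on constant scalar curvature K\"ahler (cscK) metrics, proved that a small polarised deformation of a solution has a solution if its infinitesimal deformation has a closed orbit under the complexified symmetry group. They did not prove the converse, and they pointed out that neither uniqueness nor the necessity of $\alpha$-K-stability was known. Recently Pingali and Yao \cite{PY} proved uniqueness for simple vector bundles over manifolds with discrete automorphism group, together with a lower bound for the $\alpha$-K-energy. Under their hypotheses the closed orbit condition is vacuous. Here we treat all three questions with no assumption on automorphisms.

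Let $\fh$ be the Lie algebra of invariant holomorphic vector fields on $E$ that annihilate the holomorphic $1$-forms of $X$, and let $\Gamma$ be the corresponding connected group of automorphisms of $E$. Given a solution $(\om,H)$, let $K$ be the identity component of its stabiliser in $\Gamma$. This compact group, with Lie algebra $\fk$, acts on
\[
V=H^1(X,T_E),\qquad T_E=T^{1,0}E/G^c,
\]
and so does $K^c$. The small deformations $(X_x,E_x)$ of $(X,E)$ are parametrised by the Kuranishi space, an analytic set $Z$ in a neighbourhood of $0\in V$. We call $(x,\kappa',\alpha')\in Z\times H^2(X,\RR)\times\RR$ \emph{admissible} if $\kappa'$ has type $(1,1)$ on $X_x$. For $(\kappa',\alpha')$ near $(\kappa,\alpha)$ there is a Futaki character $\chi_{\kappa',\alpha'}\in\fk^*$, which is independent of $x$ and vanishes at $(\kappa,\alpha)$; see Section \ref{subsec:kuranishi}.

\begin{definition}\label{def:poly}
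Let $\chi\in\fk^*$ be $K$-invariant. A point $x\in V$ is \emph{$\chi$-polystable} if, for every $\xi\in\fk$ such that $x_\infty=\lim_{t\to+\infty}e^{it\xi}x$ exists, we have $\chi(\xi)\geq0$, with equality only if $x_\infty\in K^cx$.
\end{definition}

For integral $\chi$ this is King's condition \cite{Ki}. For $\chi=0$ it says that $K^cx$ is closed, by the Hilbert--Mumford criterion.

\begin{theorem}\label{thm:local}
Suppose that $(X,\kappa,E)$ admits a solution of \eqref{eq:CKYM} with $\alpha>0$. For all admissible $(x,\kappa',\alpha')$ in a neighbourhood of $(0,\kappa,\alpha)$, the following are equivalent:
\begin{enumerate}
\item $(X_x,\kappa',E_x)$ admits a solution with coupling constant $\alpha'$;
\item $x$ is $\chi_{\kappa',\alpha'}$-polystable.
\end{enumerate}
If $\kappa'=c_1(L')$ for an ample $\mathbb Q$-line bundle $L'$ on $X_x$, they are also equivalent to
\begin{enumerate}
\item[(3)] $(X_x,L',E_x)$ is $\alpha'$-K-polystable, in the sense of Definition \ref{def:K}.
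\end{enumerate}
In particular, for $(\kappa',\alpha')=(\kappa,\alpha)$ a solution exists if and only if $K^cx$ is closed.
\end{theorem}

The solution in (1) is not assumed to be close to the original one. For this reason the theorem needs global results, and we prove the following two. Here $\cM_\alpha$ is the $\alpha$-K-energy of \cite{AGG} and $d_1$ is Darvas' distance on the K\"ahler forms in $\kappa$.

\begin{theorem}\label{thm:unique}
Let $(\om,H)$ be a solution of \eqref{eq:CKYM} on $(X,\kappa,E)$ with $\alpha>0$.
\begin{enumerate}
\item Every solution has the form $g^*(\om,H)$ with $g\in\Gamma$.
\item The pair $(\om,H)$ minimises $\cM_\alpha$, and there are $\delta,C>0$ such that all pairs $(\om',H')$ satisfy
\[
\cM_\alpha(\om',H')\geq\delta\inf_{g\in\Gamma}d_1(g^*\om,\om')-C.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:K}
If a polarised triple $(X,L,E)$ admits a solution of \eqref{eq:CKYM} with $\alpha>0$, then it is $\alpha$-K-polystable.
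\end{theorem}

Theorem \ref{thm:K} is a form of a conjecture of Garcia-Fernandez \cite{GF}. Our test configurations are normal, $E$ degenerates on them to a bundle, and the invariant is an intersection number. The definition in \cite{GF} uses weights and allows coherent sheaves, and we do not claim the conjecture in that generality. The smallness in Theorem \ref{thm:local} cannot be removed: for trivial $G$ the implication (3)$\Rightarrow$(1) would become the Yau--Tian--Donaldson conjecture, to which Liu has given a counterexample \cite{Liu}. We leave open whether properness of $\cM_\alpha$ implies existence.

We eliminate $H$ by solving the first equation, as was done for gravitating vortices in \cite{AGGPY} and for simple bundles in \cite{PY}. The convexity of the resulting energy comes from the Kobayashi--L\"ubke inequality, as in \cite{PY}. The main new step is Proposition \ref{prop:weak}. We write the slope inequality at all metrics near a solution and differentiate it with respect to the metric. This forces the initial velocity of the geodesic towards any weak minimiser into the kernel of the linearised equations. It replaces the twisted equations used for cscK metrics in \cite{BB,BDL2}. The passage from there to properness and K-polystability follows the pattern of Darvas--Rubinstein \cite{DR} and Berman--Darvas--Lu \cite{BDL2}, and Proposition \ref{prop:degen} adapts an idea of Chen and Sun \cite{CS}.

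For existence we reduce to finite dimensions, following \cite{Sz,GT}. The reduced symplectic form need not be K\"ahler (see \cite{Or}), so we use a degree argument that does not require this. Variations of $(\kappa,\alpha)$ with fixed complex structure were studied in \cite[\S4]{AGG}. Related local results for cscK metrics and for equations on bundles are in \cite{ST} and \cite{De}.

\medskip
\textbf{Outline:} Section \ref{sec:back} collects background. Theorem \ref{thm:unique} is proved in Section \ref{sec:unique} and Theorem \ref{thm:K} in Section \ref{sec:degen}. Section \ref{sec:slice} constructs the finite dimensional model, and Section \ref{sec:local} proves Theorem \ref{thm:local}. Section \ref{sec:ex} works out an example.

\section{Background on the CKYM equations}\label{sec:back}

\subsection{The $\alpha$-K-energy}

Let $n=\dim X$. The form $-\tr$ is an invariant inner product on $\fg=\Lie G$. We extend it complex bilinearly, so that $\tr$ is positive on $i\fg$. Fix $\om\in\kappa$, and let $\cH$ be the space of smooth $\phi$ with $\om_\phi=\om+i\partial\dbar\phi>0$. We write $\Delta=\Lambda i\partial\dbar$, and define the $(1,0)$-vector field $Y_u$ of a function $u$ by $\iota_{Y_u}\om_\phi=i\dbar u$. The velocity $\sigma\in\Omega^0(i\ad H)$ of a path of reductions is normalised so that $e^{ts/2}H$ has velocity $s$. Then $\dot F=-\dbar\partial_H\sigma$.

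Put $\lambda=iz/n$ and $R=iF-\lambda\om_\phi$. The invariant element $\lambda\in i\fg$ is determined by the condition $\int\tr(\eta R)\wedge\om_\phi^{n-1}=0$ for all invariant $\eta\in i\fg$. We call $H$ Hermitian--Yang--Mills (HYM) if $\Lambda R=0$, and in that case
\[
-n(n-1)\tr R^2\wedge\om_\phi^{n-2}=|R|^2\om_\phi^n .
\]
Let $\nu\kappa^n$ be the integral of the left hand side, and let $\bar s$ be the mean of $\Lambda\Ric=S_g/2$. Both $\nu$ and $\bar s$ are topological. The system \eqref{eq:CKYM} becomes
\[
\Lambda R=0,\qquad m:=\bar s-\Lambda\Ric+\alpha(|R|^2-\nu)=0 .
\]

The Monge--Amp\`ere energy $\cI$, the K-energy $\cM$ and a third functional $\cN$ are defined, up to constants, by their derivatives at $(\phi,H)$ in the direction $(u,\sigma)$:
\begin{equation}\label{eq:first}
\begin{split}
d\cI&=\int u\,\om_\phi^n,\qquad d\cM=\int u(\bar s-\Lambda\Ric)\,\om_\phi^n,\\
d\cN&=-2n\int\tr\big((\sigma-u\lambda)R\big)\wedge\om_\phi^{n-1}-n(n-1)\int u\tr R^2\wedge\om_\phi^{n-2}.
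\end{split}
\end{equation}
We take $\cI(0)=0$. The $\alpha$-K-energy \cite{AGG,FS,PY} is
\[
\cM_\alpha=\cM+\alpha(\cN-\nu\cI).
\]
It depends only on $(\om_\phi,H)$, and its critical points are the solutions of \eqref{eq:CKYM}.

The functional $\cN$ is the Bott--Chern functional (see \cite{Do}) of the characteristic form $-n\tr R^2\wedge\om^{n-1}$. Thus, for a family $(\phi,H)$ parametrised by a Riemann surface $\Sigma$,
\begin{equation}\label{eq:BC}
i\partial\dbar\cN=-n\int_X\tr\widehat R^2\wedge\widehat\om^{\,n-1},\qquad
i\partial\dbar\cI=\frac1{n+1}\int_X\widehat\om^{\,n+1},
\end{equation}
where $\widehat\om=\om+i\partial\dbar\phi$ and $\widehat R=i\widehat F-\lambda\widehat\om$ are computed on $X\times\Sigma$.

\begin{lemma}[cf.\ \cite{AGG,PY}]\label{lem:second}
Let $(\phi_t,H_t)$ be a smooth path with velocity $(u,\sigma)$. Put $b=\ddot\phi-|\partial u|^2$ and $\beta=\dbar\sigma-\iota_{Y_u}F$. At any time at which $H_t$ is HYM for $\om_{\phi_t}$,
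\[
\frac{d^2}{dt^2}\cN=\int\big(2|\beta|^2+b|R|^2\big)\om_{\phi_t}^n .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:BC} with $t=\tau+\bar\tau$, and split the tangent bundle of $X\times\CC$ by means of the field $\partial_\tau-Y_u$. In this splitting
\[
\widehat\om=\om_{\phi_t}+b\,id\tau\wedge d\bar\tau,\qquad
\widehat R=R+id\tau\wedge\beta+i\beta^*\wedge d\bar\tau+\rho\,id\tau\wedge d\bar\tau
\]
for some section $\rho$. The coefficient of $id\tau\wedge d\bar\tau$ in $-n\tr\widehat R^2\wedge\widehat\om^{\,n-1}$ is
\[
2n\tr(i\beta^*\wedge\beta)\wedge\om_{\phi_t}^{n-1}-n(n-1)b\tr R^2\wedge\om_{\phi_t}^{n-2}-2n\tr(\rho R)\wedge\om_{\phi_t}^{n-1}.
\]
The last term vanishes because $\Lambda R=0$.
\end{proof}

For fixed $\phi$, the functional $\cN$ is Donaldson's functional. Along $H_t=e^{ts/2}H$ the formula for $\dot F$ gives
\begin{equation}\label{eq:don}
\frac d{dt}\tr(s\Lambda R)=\tfrac12\Delta|s|^2-|\dbar s|^2_{H_t},\qquad
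\frac{d^2}{dt^2}\cN=2\int|\dbar s|_{H_t}^2\,\om_\phi^n .
\end{equation}

\subsection{The moment map}

Fix the symplectic form $\om$ and the reduction $H$. Let $\cJ$ be the space of $\om$-compatible almost complex structures, $\cA$ the space of connections on $H$, and $\tG$ the group of automorphisms of $H$ that cover Hamiltonian diffeomorphisms. A point $(J,A)\in\cJ\times\cA$ determines an invariant almost complex structure $I$ on $E$. Left multiplication by $I$ defines a complex structure $\bI$ on $\cJ\times\cA$. The infinitesimal action of $\zeta\in\Lie\tG$ is $P\zeta=-\LD_\zeta I$, where $\LD$ is the Lie derivative.

We identify $\zeta$ with the pair $(u_\zeta,\sigma_\zeta)$ given by $\iota_\zeta\om=\frac12du_\zeta$, $\int u_\zeta\om^n=0$ and $\sigma_\zeta=-2iA\zeta$. Suppose that $I$ is integrable. Then $I\zeta$ is the real part of the field with horizontal part $Y_{u_\zeta}$ and vertical part $-\sigma_\zeta$. Hence
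\begin{equation}\label{eq:Izeta}
\LD_{I\zeta}(\om,H)=(i\partial\dbar u_\zeta,\sigma_\zeta),\qquad \bI P\zeta=-\LD_{I\zeta}I,
\end{equation}
and $\zeta$ is holomorphic if and only if $\dbar Y_{u_\zeta}=0$ and $\dbar\sigma_\zeta=\iota_{Y_{u_\zeta}}F$.

Write $d\cM_\alpha=\int(m_1u+\tr m_2\sigma)\om^n$. The expression for $\mathbf m=(m_1,m_2)$ given by \eqref{eq:first} makes sense on all of $\cJ\times\cA$ if we use the Hermitian scalar curvature, and $m_1$ always has mean zero. Set
\[
\langle\mu,\zeta\rangle=\int(m_1u_\zeta+\tr m_2\sigma_\zeta)\,\om^n .
\]

\begin{proposition}[{\cite[Prop.\ 2.3.1]{GF}, \cite[\S2]{AGG}}]\label{prop:mm}
For $\alpha>0$, a positive combination $\varpi_\alpha$ of the Donaldson--Fujiki form and $\alpha$ times the Atiyah--Bott form is a $\tG$-invariant K\"ahler form on $\cJ\times\cA$, and $\mu$ is an equivariant moment map: $d\langle\mu,\zeta\rangle=\varpi_\alpha(P\zeta,\cdot)$.
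\end{proposition}

The next lemma is essentially in \cite[\S4]{AGG} and \cite{AGG2}.

\begin{lemma}\label{lem:Q}
Let $(\om,H)$ be a solution, and let $Q$ be the linearisation of $\mathbf m$ with respect to $(u,\sigma)$.
\begin{enumerate}
\item $Q$ is symmetric and elliptic, and $\ker Q=\RR\oplus\fk$, where $\RR$ denotes the constant functions. Its image is $(\ker Q)^\perp$.
\item $\fh=\fk\oplus I\fk$ and $\Gamma=K\exp(I\fk)$. Moreover $\cM_\alpha$ is $\Gamma$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $Q$ is the Hessian of $\cM_\alpha$ at a critical point. Lemma \ref{lem:second} and the second variation of the K-energy give
\[
\langle Q(u,\sigma),(u,\sigma)\rangle=\|\dbar Y_u\|^2+2\alpha\|\dbar\sigma-\iota_{Y_u}F\|^2,
\]
which identifies the kernel. The diagonal entries of $Q$ have the symbols of $\Delta^2$ and $-2\alpha\Delta$, and the other two entries have order at most two. So $Q$ is Fredholm of index zero from $C^{k+4,1/2}\times C^{k+3,1/2}$ to $C^{k,1/2}\times C^{k+1,1/2}$ for every $k$. This proves (1).

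By Hodge theory, any $\zeta\in\fh$ can be written as $\zeta_0+I\zeta_1$ with $\zeta_j\in\Lie\tG$. Its flow maps solutions to solutions, so $(u_{\zeta_1},\sigma_{\zeta_1})\in\ker Q$ by \eqref{eq:Izeta}. Thus $\zeta_1\in\fk$, and then $\zeta_0\in\fk$. The sum is direct by \eqref{eq:Izeta}. Hence $K^c\to\Gamma$ is onto, which gives the polar decomposition. Finally, $d\cM_\alpha$ is $\Gamma$-invariant, so $g^*\cM_\alpha-\cM_\alpha$ is constant for $g\in\Gamma$. The constant is zero because the orbit of $(\om,H)$ is connected and consists of critical points.
\end{proof}

\subsection{The space of K\"ahler potentials}

We use the following results.

\smallskip
(A) (Chen \cite{Ch}.) Any $\phi,\psi\in\cH$ are joined by a weak geodesic $\phi_t$, $t\in[0,1]$, with bounded Laplacian. It is a limit in $C^1(X\times[0,1])$ of smooth paths in $\cH$ from $\phi$ to $\psi$ along which $b>0$. It is convex in $t$, and $\cI(\phi_t)$ is affine. Bounded geodesics depend monotonically on their endpoints. We denote the initial velocity by $v(\phi,\psi)$. It satisfies $|v(\phi,\psi)|\leq\|\psi-\phi\|_\infty$ and
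\begin{equation}\label{eq:vint}
\int v(\phi,\psi)\,\om_\phi^n=\cI(\psi)-\cI(\phi).
\end{equation}

(B) (Darvas \cite{Da}; see also \cite{DR,BDL1}.) The formula $d_1(\phi,\psi)=\int|v(\phi,\psi)|\om_\phi^n$ defines a distance, which is comparable to $\int|\phi-\psi|(\om_\phi^n+\om_\psi^n)$. The completion $\cH^1$ is the space of finite energy potentials, and $d_1$-convergence implies $L^1$-convergence. Geodesics extend to $\cH^1$, are $d_1$-geodesics, and depend continuously on their endpoints. The energy $\cI$ is continuous, and $d_1(\phi,\psi)=\cI(\psi)-\cI(\phi)$ if $\phi\leq\psi$. We identify K\"ahler forms with \emph{normalised} potentials, those with $\cI=0$. Then $\Gamma$ acts by isometries on the normalised elements of $\cH^1$.

(C) (Berman--Berndtsson \cite[\S3]{BB}.) The K-energy is the sum of the entropy $\int\log(\om_\phi^n/\om^n)\om_\phi^n$ and of terms that are Lipschitz for the uniform norm. Extended by this formula, it is convex along the geodesics in (A), and
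\[
\cM(\psi)\geq\cM(\phi)+\int v(\phi,\psi)(\bar s-\Lambda\Ric\om_\phi)\,\om_\phi^n .
\]

(D) (\cite{BBEGZ}, \cite[\S4]{BDL1}.) A $d_1$-bounded sequence in $\cH$ on which $\cM$ is bounded above has a subsequence that converges in $\cH^1$.

\section{Uniqueness and properness}\label{sec:unique}

In this section $(\om,H)$ is a solution, and $\cM_\alpha(\om,H)=0$.

\subsection{The reduced energy}

\begin{lemma}\label{lem:HYM}
Every $\om_\phi$ admits a HYM reduction $H_\phi$. It minimises $\cN(\phi,\cdot)$ and is unique up to the automorphisms $e^{s/2}\in\Gamma$, with $s\in\Omega^0(i\ad H_\phi)$ parallel. Locally it can be chosen to depend smoothly on $\phi$.
\end{lemma}

\begin{proof}
The minimising property and uniqueness follow from \eqref{eq:don}. For connected $G$, the existence of a HYM reduction is equivalent to slope polystability \cite{AB}, which depends only on $\kappa$. For disconnected $G$, apply this over the finite cover $E/G^c_0$ of $X$. The HYM reductions there form a complete simply connected manifold of non-positive curvature, so one of them is fixed by the deck group.

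We prove smooth dependence near $\phi=0$; the argument is the same at any point. By the implicit function theorem there is $s=s(\phi)$, orthogonal to the parallel sections, such that
\[
\eta=\Ad(e^{-s/2})\Lambda R(\om_\phi,e^{s/2}H)
\]
is an $H$-parallel section of $i\ad H$. Since $\eta$ is holomorphic, integration by parts shows that $\int\tr(\eta R)\wedge\om_{\phi'}^{n-1}$ is the same for all pairs $(\phi',H')$. It vanishes for $(0,H)$. Hence $\int\tr(\eta\Ad(e^{s/2})\eta)\,\om_\phi^n=0$. As $\Ad(e^{s/2})$ is a positive operator, $\eta=0$.
\end{proof}

Put $\cN(\phi)=\cN(\phi,H_\phi)$ and $\cF(\phi)=\cM_\alpha(\phi,H_\phi)$, and let $m(\phi)$ be the function $m$ of the pair $(\phi,H_\phi)$. Then $\cF(\phi)\leq\cM_\alpha(\phi,H')$ for all $H'$, and $\cF$ is $\Gamma$-invariant. For $\psi\in\cH^1$ define $\oF(\psi)$ as the lower limit of $\cF(\psi')$ when $\psi'\in\cH$ tends to $\psi$. This function is lower semicontinuous.

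\begin{lemma}\label{lem:convex}
Let $\phi,\psi\in\cH$ be joined by the geodesic $\phi_t$. Then
\begin{align}
\cN(\psi)&\geq\cN(\phi)+\int v(\phi,\psi)\,|R(\om_\phi,H_\phi)|^2\,\om_\phi^n,\label{eq:slopeN}\\
\cF(\psi)&\geq\cF(\phi)+\int v(\phi,\psi)\,m(\phi)\,\om_\phi^n,\label{eq:slope}\\
\oF(\phi_t)&\leq(1-t)\cF(\phi)+t\cF(\psi).\label{eq:convex}
\end{align}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:second} and \ref{lem:HYM}, $\cN$ is convex along the smooth paths in (A). Its derivative in the direction $u$ is $\int u|R|^2\om_\phi^n$. Passing to the limit gives \eqref{eq:slopeN}. Together with (C) and \eqref{eq:vint}, this gives \eqref{eq:slope}.

The measure $|R|^2\om_\phi^n$ is positive and has fixed mass $\nu\kappa^n$. So $\cN$ is Lipschitz for the uniform norm. It therefore extends to uniform limits of elements of $\cH$, and the extension is convex along $\phi_t$. Now fix $t$. Approximate the bounded density $\om_{\phi_t}^n/\om^n$ almost everywhere by uniformly bounded, smooth, positive densities of the same mass. Yau's theorem and Ko\l odziej's stability theorem \cite{Ko} give $\psi_j\in\cH$ with these densities and with $\psi_j\to\phi_t$ uniformly. Then $\cM$, $\cN$ and $\cI$ all converge along $\psi_j$, and \eqref{eq:convex} follows from (C).
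\end{proof}

Taking $\phi=0$ in \eqref{eq:slope} shows that $\cF\geq0$. In the same way, every solution minimises $\cM_\alpha$.

\subsection{Weak minimisers}

\begin{lemma}\label{lem:v}
For $\phi\in\cH$, the map $v(\phi,\cdot)$ extends to a Lipschitz map $\cH^1\to L^1(\om_\phi^n)$, with a constant independent of $\phi$. For $\psi\in\cH^1$ and $u\in C^\infty(X)$, we have $v(\varepsilon u,\psi)\to v(0,\psi)$ in $L^1$ as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
The first part is the argument of Crandall and Tartar \cite{CT}. Given $\psi,\psi'\in\cH$, let $\psi''\in\cH$ be a regularised maximum of the two. The map $v(\phi,\cdot)$ preserves order. By \eqref{eq:vint} and the concavity of $\cI$ on line segments,
\begin{align*}
\int|v(\phi,\psi)-v(\phi,\psi')|\,\om_\phi^n&\leq2\cI(\psi'')-\cI(\psi)-\cI(\psi')\\
&\leq\int(\psi''-\psi)\om_\psi^n+\int(\psi''-\psi')\om_{\psi'}^n .
\end{align*}
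Let $\psi''\to\max(\psi,\psi')$ and apply (B).

By the first part, it suffices to prove the second for $\psi\in\cH$. Let $\phi^\varepsilon_t$ be the geodesic from $\varepsilon u$ to $\psi$, and let $v_\varepsilon$ be its initial velocity. By monotonicity, $|\phi^\varepsilon_t-\phi^0_t|\leq\|\varepsilon u\|_\infty$. By convexity, $v_\varepsilon\leq(\phi_t^\varepsilon-\varepsilon u)/t$ for each $t>0$. Hence $\limsup_{\varepsilon\to0} v_\varepsilon\leq v_0$ pointwise. The $v_\varepsilon$ are uniformly bounded, and $\int v_\varepsilon\om^n\to\int v_0\om^n$ by \eqref{eq:vint}. So $v_\varepsilon\to v_0$ in $L^1$.
\end{proof}

It follows that \eqref{eq:vint} holds for all $\psi\in\cH^1$, and so does \eqref{eq:slope} with $\oF(\psi)$ on the left.

\begin{proposition}\label{prop:weak}
If $\psi\in\cH^1$ is normalised and $\oF(\psi)\leq0$, then $\om_\psi=\exp(I\xi)^*\om$ for some $\xi\in\fk$.
\end{proposition}

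\begin{proof}
For $\xi\in\fk$, let $\phi^\xi_t$ be the normalised potential of $\exp(tI\xi)^*\om$. This is a smooth geodesic with initial velocity $u_\xi$, so $d_1(0,\phi^\xi_1)=\|u_\xi\|_{L^1}$. By Lemma \ref{lem:Q}, the potentials $\phi_1^\xi$ form the $\Gamma$-orbit of $0$. Bounded closed subsets of this orbit are therefore compact. After acting by $\Gamma$, we may assume that $0$ is a point of the orbit closest to $\psi$. We must show that $\psi=0$.

Let $\fn=\RR\oplus\{u_\xi:\xi\in\fk\}$, and let $f$ be a smooth function orthogonal to $\fn$. By Lemma \ref{lem:Q} we can solve $Q(u,\sigma)=(f,0)$. The velocity $\sigma'$ of the family $H_{\varepsilon u}$ at $\varepsilon=0$ also makes the second component of $Q(u,\sigma')$ vanish. Hence $\sigma-\sigma'$ is parallel, $Q(u,\sigma')=(f,0)$, and $m(\varepsilon u)=\varepsilon f+O(\varepsilon^2)$ uniformly. Now \eqref{eq:slope} gives
\[
\int v(\varepsilon u,\psi)\,m(\varepsilon u)\,\om_{\varepsilon u}^n\leq\oF(\psi)-\cF(\varepsilon u)\leq0
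\]
for small $\varepsilon$ of either sign. Divide by $\varepsilon$ and let $\varepsilon\to0^\pm$. By Lemma \ref{lem:v}, the function $v=v(0,\psi)$ satisfies $\int vf\om^n=0$. As $\fn$ is finite dimensional, $v\in\fn$. Its mean is zero by \eqref{eq:vint}, so $v=u_\xi$ for some $\xi\in\fk$.

Let $\psi_t$ be the geodesic from $0$ to $\psi$. For smooth endpoints, convexity in $t$ gives $\psi_t\geq tv(0,\psi)$. By approximation, our geodesic satisfies $\psi_t\geq tu_\xi$ almost everywhere. This then holds everywhere, because $\psi_t$ is quasi-plurisubharmonic. Thus $\psi_t\geq\phi^\xi_t-Ct^2$. Since $\cI(\psi_t)=\cI(\phi^\xi_t)=0$, (B) yields $d_1(\psi_t,\phi_t^\xi)\leq2C\kappa^nt^2$. Therefore
\[
d_1(0,\psi)\leq d_1(\phi_t^\xi,\psi)\leq(1-t)\,d_1(0,\psi)+2C\kappa^nt^2 .
\]
Letting $t\to0$ gives $d_1(0,\psi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Any solution $(\om',H')$ minimises $\cM_\alpha$. By Proposition \ref{prop:weak}, $\om'=g^*\om$ for some $g\in\Gamma$. Then $H'$ and $g^*H$ are HYM for the same K\"ahler form, and Lemma \ref{lem:HYM} gives (1).

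Let $d_\Gamma(\psi)$ be the distance from a normalised $\psi$ to the orbit of $0$. For (2) it suffices to find $\delta>0$ such that $\cF\geq\delta d_\Gamma$ on $\{d_\Gamma\geq1\}$. If there is none, there are normalised $\psi_k\in\cH$ with
\[
T_k=d_1(0,\psi_k)=d_\Gamma(\psi_k)\geq1,\qquad\cF(\psi_k)\leq T_k/k .
\]
Let $\psi_k'$ be the point at distance $1$ from $0$ on the geodesic to $\psi_k$. Then $d_\Gamma(\psi_k')=1$ by the triangle inequality, and $\oF(\psi'_k)\leq1/k$ by \eqref{eq:convex}. Choose a normalised $\psi''_k\in\cH$ within $1/k$ of $\psi_k'$ such that $\cF(\psi_k'')\leq2/k$. By \eqref{eq:slopeN}, $\cN(\psi''_k)$ is bounded below, so $\cM(\psi''_k)$ is bounded above. By (D), a subsequence converges to some $\psi$ with $d_\Gamma(\psi)=1$ and $\oF(\psi)\leq0$. This contradicts Proposition \ref{prop:weak}.
\end{proof}

\section{Degenerations and K-polystability}\label{sec:degen}

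\subsection{Regular degenerations}

A \emph{regular degeneration} of $(X,\kappa,E)$ consists of a smooth path of pairs $(\om_t,H_t)$, $t\geq0$, and of smooth isomorphisms $f_t$ from $E$ to a fixed principal bundle over a compact manifold, subject to two conditions. First, the push-forwards by $f_t$ of $I$, $\om_t$, $H_t$ and of the velocity of the path converge in $C^\infty$ at an exponential rate. Second, the limit is a holomorphic bundle $E_\infty\to X_\infty$ with a K\"ahler form and a reduction.

By \eqref{eq:first}, the derivative of $\cM_\alpha(\om_t,H_t)$ then converges exponentially to a number $w$, the \emph{weight}. Thus $\cM_\alpha(\om_t,H_t)=wt+O(1)$.

\begin{proposition}\label{prop:degen}
If $(X,\kappa,E)$ admits a solution, then every regular degeneration has weight $w\geq0$. If $w=0$, then $(X_\infty,E_\infty)\cong(X,E)$.
\end{proposition}

\begin{proof}
Let $(\om,H)$ be a solution. The inequality follows from Theorem \ref{thm:unique}. Suppose that $w=0$, and consider integer times $k$. The functional $\cM_\alpha$ is bounded on the pairs $(\om_k,H_k)$. By Theorem \ref{thm:unique}, after changing these pairs and the $f_k$ by elements of $\Gamma$, the normalised potentials $\phi_k$ of $\om_k$ are $d_1$-bounded. The curvatures of $\om_k$ and $H_k$ are uniformly bounded, and the Green functions of $\om_k$ are uniformly bounded below.

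By (B), $\int|\phi_k|(\om^n+\om_k^n)\leq C$. Green's formula, applied to $\Delta_\om\phi_k\geq-n$ and to $\Delta_{\om_k}\phi_k\leq n$, gives $|\phi_k|\leq C$. The Chern--Lu inequality gives
\[
\Delta_\om(\log\Lambda_\om\om_k+C_1\phi_k)\geq\Lambda_\om\om_k-C_2,
\]
so $\om_k\leq C\om$ by the maximum principle. Exchanging the two metrics gives $\om\leq C\om_k$.

Now $\cM(\phi_k)$ is bounded, so $\cN(\phi_k,H_k)\leq C$. Integrating \eqref{eq:first} along the segment $t\phi_k$, with $H_k$ fixed, shows that $\cN(0,H_k)\leq C$. After acting by the automorphisms in Lemma \ref{lem:HYM}, we may assume that $H$ is the HYM reduction for $\om$ closest to $H_k$ in $L^2$. Then $H_k=e^{s/2}H$, with $s=s_k$ orthogonal to the parallel sections. Along $e^{ts/2}H$ the norm $|\dbar s|^2$ is at least $e^{-Ct\|s\|_\infty}|\dbar s|^2_H$. So \eqref{eq:don} and the Poincar\'e inequality give
\[
\|s\|_{L^2}^2\leq C\|\dbar s\|_{L^2}^2\leq C(1+\|s\|_\infty).
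\]
The first identity in \eqref{eq:don}, integrated in $t$, gives $\Delta|s|^2\geq-C|s|$. By Green's formula, $\|s\|_\infty^2\leq C\|s\|_{L^2}^2+C\|s\|_\infty$. Hence $\|s_k\|_\infty\leq C$.

Thus the maps $f_k$ cover uniformly bi-Lipschitz maps, and they send $H$ into a fixed compact set. They are holomorphic for a sequence of complex structures on the target that converges smoothly. A subsequence therefore converges to an equivariant holomorphic map $E\to E_\infty$ covering a bi-Lipschitz homeomorphism. This is the required isomorphism.
\end{proof}

\subsection{Test configurations}

Let $\kappa=c_1(L)$, with $L$ an ample $\mathbb Q$-line bundle. A \emph{test configuration} for $(X,L,E)$ is a normal ample test configuration $(\cX,\cL)\to\CC$ for $(X,L)$, as in \cite{BHJ1}, together with a $\CC^*$-equivariant holomorphic principal $G^c$-bundle $\cE\to\cX$ that restricts to $E$ over $1$. Compactify it trivially over $\infty\in\PP^1$ and put $\ell=c_1(\cL)$. Computing Chern--Weil classes on a resolution, define
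\[
\DF_\alpha=2\pi K_{\cX/\PP^1}\cdot\ell^n+\frac{\bar s-\alpha\nu}{n+1}\,\ell^{n+1}-\alpha n\,\big[\tr(iF_\cE-\lambda\ell)^2\big]\cdot\ell^{n-1}.
\]
For $\alpha=0$ this is a positive multiple of the Donaldson--Futaki invariant.

\begin{definition}\label{def:K}
The triple $(X,L,E)$ is \emph{$\alpha$-K-polystable} if $\DF_\alpha\geq0$ for all test configurations, with equality only if $(\cX,\cL)$ is a product configuration and $(\cX_0,\cE_0)\cong(X,E)$.
\end{definition}

Choose a smooth $S^1$-invariant metric on $\cL$ that is positive on the fibres and of Fubini--Study type near $\cX_0$. Choose also a smooth $S^1$-invariant reduction of $\cE$. Pulling back from the fibre over $\tau$, with $|\tau|^2=e^{-t}$, gives a path $(\psi_t,H_t)$ on $(X,E)$. The slopes of $\cN$ and $\cI$ along it follow from \eqref{eq:BC} and Stokes' theorem (cf.\ \cite{FS}). The slope of $\cM$ is the non-Archimedean K-energy \cite{BHJ2}. Together these give
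\begin{equation}\label{eq:NA}
2\pi\lim_{t\to\infty}\frac{\cM_\alpha(\psi_t,H_t)}t=\DF_\alpha-2\pi(\cX_0-\cX_{0,\mathrm{red}})\cdot\ell^n\leq\DF_\alpha .
\end{equation}
If $\cX\to\CC$ is a submersion, the path is a regular degeneration to $(\cX_0,\cE_0)$, of weight $\DF_\alpha/2\pi$.

\begin{proof}[Proof of Theorem \ref{thm:K}]
Let $(\om,H)$ be a solution. Theorem \ref{thm:unique} and \eqref{eq:NA} give $\DF_\alpha\geq0$. Suppose that $\DF_\alpha=0$. Then $\cX_0$ is reduced and $\cF(\psi_t)=o(t)$.

By \cite{PS} and \cite[Prop.\ 2.7]{Be}, there is a geodesic ray $\phi_t$ with $\phi_0=0$ and $|\phi_t-\psi_t|\leq C$. Let $\phi_{T,t}$, $t\in[0,T]$, be the geodesic from $0$ to $\psi_T$. By monotonicity, $|\phi_{T,t}-\phi_t|\leq Ct/T$. Letting $T\to\infty$ in \eqref{eq:convex} gives $\oF(\phi_t)\leq0$. So each $\om_{\phi_t}$ has the form given by Proposition \ref{prop:weak}. Geodesic segments are unique and $\cI(\phi_t)$ is linear in $t$. Hence $\phi_t=\phi^\xi_t+c_0t$ for a fixed $\xi\in\fk$ and $c_0\in\RR$.

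We now argue as in \cite{Be,BDL2}. Let $h$ be a metric on $L$ with curvature $2\pi\om$. Then $he^{-2\pi\phi_t}$ is the pull-back of $h$ by the flow of a lift of $I\xi$. For divisible $k$, this flow acts diagonalisably on $H^0(X,L^k)$ with real weights. For a non-zero section $s$, it follows that $\sup_X|s|^2_{h^k}e^{-2\pi k\phi_t}$ is comparable to $e^{-w(s)t}$, where $w(s)$ is the least weight occurring in $s$, suitably normalised. Since $\phi_t-\psi_t$ is bounded and $\cX_0$ is reduced, this quantity is also comparable to $e^{-j(s)t}$. Here $j(s)$ is the largest integer $j$ such that $\tau^{-j}$ times the invariant extension of $s$ is holomorphic on $\cX$. So $w=j$. The weights are therefore integers, and the filtration defined by $(\cX,\cL)$ is the weight filtration of a $\CC^*$-action. This filtration determines the test configuration \cite[\S2]{BHJ1}, so $(\cX,\cL)$ is a product.

In particular $(\psi_t,H_t)$ is a regular degeneration of weight zero. Proposition \ref{prop:degen} gives $(\cX_0,\cE_0)\cong(X,E)$.
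\end{proof}

\section{Deformation of complex structures on pairs}\label{sec:slice}

From now on $(\om,H)$ is a solution on $(X,\kappa,E)$, with complex structures $J$ on $X$ and $I$ on $E$. Neighbourhoods are shrunk when necessary.

\subsection{The Kuranishi family}\label{subsec:kuranishi}

Apply Kuranishi's theorem \cite{Ku} to the Dolbeault complex of $T_E$, as in \cite{Hu}, using the $K$-invariant metrics defined by $(\om,H)$. We obtain a $K$-equivariant holomorphic map $x\mapsto I_x$ from a neighbourhood of $0\in V$ to the invariant almost complex structures on $E$ that are standard on the fibres. It satisfies $I_0=I$, and $dI_0(x)$ is the harmonic representative of $x$. The integrable $I_x$ are parametrised by an analytic set $Z$. Every integrable structure close to $I$ is carried to one of them by a smooth bundle automorphism close to the identity.

Let $J_x$ be the structure induced on $X$. By semicontinuity and the Fr\"olicher inequality, the manifolds $X_x$ with $x\in Z$ small have the same Hodge numbers as $X$, and their holomorphic forms are closed.

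For $\xi=\xi_0+i\xi_1\in\fk^c$ put $\rho_x\xi=\xi_0+I_x\xi_1$. By equivariance and holomorphicity,
\begin{equation}\label{eq:rho}
\LD_{\rho_x\xi}I_x=-dI_x(\xi x)\qquad(x\in Z).
\end{equation}

\begin{lemma}\label{lem:orbit}
Let $x\in Z$ and $\xi\in\fk$. As long as $x_t=e^{it\xi}x$ stays in a small invariant neighbourhood of $0$, it lies in $Z$, and the flow $f_t$ of $I_{x_t}\xi$ is an isomorphism $E_x\to E_{x_t}$.
\end{lemma}

\begin{proof}
The equations of $Z$ vanish at $e^{\tau\xi}x$ for real $\tau$, and hence for complex $\tau$ by analytic continuation. By \eqref{eq:rho}, $f_t^*I_{x_t}$ is constant.
\end{proof}

\begin{lemma}\label{lem:aut}
For small $x\in Z$, the algebra $\fh_x$ of $(X_x,E_x)$ is isomorphic to the stabiliser of $x$ in $\fk^c$.
\end{lemma}

\begin{proof}
For an invariant vector field $\zeta$ on $E$, let $a_x(\zeta)$ be the linear form $\theta\mapsto\int\theta(\zeta)\om^n$ on the holomorphic $1$-forms of $X_x$. If $\zeta$ is holomorphic, then $\theta(\zeta)$ is constant. So $\fh_x$ is defined by the equations $\LD_\zeta I_x=0$ and $a_x(\zeta)=0$. Elements of $\fk$ are $\om$-Hamiltonian, and $\theta$ is closed and of type $(1,0)$. Hence $a_x\circ\rho_x=0$. By \eqref{eq:rho}, $\rho_x$ maps the stabiliser of $x$ into $\fh_x$.

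By Lemma \ref{lem:Q}, $\rho_0$ is an isomorphism onto $\fh$. So for small $x$, any $\zeta$ is uniquely of the form $\rho_x\xi+\zeta'$ with $\zeta'$ orthogonal to $\fh$. If $\zeta\in\fh_x$, then
\[
\LD_{\zeta'}I_x=dI_x(\xi x),\qquad a_x(\zeta')=0 .
\]
We claim that $\xi x=0$ and $\zeta'=0$. If this fails along a sequence $x\to0$, normalise so that $|\xi x|+\|\zeta'\|_{L^2}=1$. By elliptic estimates, a subsequence of $(\xi x,\zeta')$ converges to a non-zero pair $(y,\zeta'')$ with $\LD_{\zeta''}I=dI_0(y)$. The holomorphic $1$-forms vary continuously, so $a_0(\zeta'')=0$. The form $dI_0(y)$ is harmonic and exact, so $y=0$. Then $\zeta''\in\fh\cap\fh^\perp=0$, a contradiction.
\end{proof}

We now define the Futaki character. Let $\xi\in\fk$, and let $\om'$ be a closed $\xi$-invariant $2$-form on $X$. Then $\iota_\xi\om'$ is exact. Indeed, it is closed and vanishes along the minimum set of $u_\xi$. The group $H^1(X,\RR)$ restricts injectively to that set, because $u_\xi$ is a Morse--Bott function with even indices.

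Consequently $\langle\mu,\xi\rangle$ is defined, for coupling constant $\alpha'$, on any $\xi$-invariant set of data consisting of a symplectic form in $\kappa'$, a compatible almost complex structure, a reduction and a connection. Its value is constant under deformations of such data, by the equivariant Moser lemma and Proposition \ref{prop:mm}. We define $\chi_{\kappa',\alpha'}(\xi)$ to be this value for data close to the given solution. Using $K$-invariant data, we see that $\chi_{\kappa',\alpha'}$ is linear, $K$-invariant and continuous in $(\kappa',\alpha')$, and that $\chi_{\kappa,\alpha}=0$.

\subsection{Reduction to finite dimensions}

Write $p=(x,\kappa',\alpha')$ and $p_0=(0,\kappa,\alpha)$, where $x\in V$ need not lie in $Z$. For a $2$-form $\eta$, let $\Pi_x\eta$ be its restriction to the $(0,1)$-vectors of $J_x$. These form a graph over $T^{0,1}X$, so we regard $\Pi_x\eta$ as an element of $\Omega^{0,2}(X)$. It depends holomorphically on $x$.

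Let $V_1$ be the kernel of the map $V\to H^{0,2}(X)$ that sends $x$ to the class of $\frac d{dt}|_{0}\Pi_{tx}\om$. Since $K$ is connected, it acts trivially on $H^{0,2}(X)$. Hence $V=V_1\oplus V_2$, with $K$ acting trivially on $V_2$. We write $x=y+a$ accordingly, and put $q=(a,\kappa',\alpha')$.

\begin{lemma}\label{lem:forms}
For $p$ near $p_0$ there is a smooth $K$-equivariant family of symplectic forms
\[
\om^0_p=\om+h_{\kappa'}+2d\Re\gamma_p\in\kappa',\qquad\gamma_p\in\Omega^{0,1}(X),\quad\gamma_{p_0}=0,
\]
where $h_{\kappa'}$ is the harmonic form in $\kappa'-\kappa$. If $p$ is admissible, $\om_p^0$ is K\"ahler on $X_x$. At $p_0$, the derivative of $\gamma_p$ in the directions of $V_1$ is complex linear, and that of $\Pi_x\om^0_p$ is zero.
\end{lemma}

\begin{proof}
Define $\gamma_p\in\operatorname{im}\dbar^*$ by the linear equation $\dbar^*\Pi_x\om_p^0=0$. The operator acting on $\gamma_p$ is a small perturbation of $\dbar^*\dbar$, which is invertible on $\operatorname{im}\dbar^*$. So $\gamma_p$ exists and is unique, smooth and equivariant. Differentiating in a direction $y\in V_1$ gives $\dbar^*(\dbar\dot\gamma+\dot\Pi\om)=0$. Here $\dot\Pi\om$ is $\dbar$-exact and complex linear in $y$. This proves the last assertion.

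If $p$ is admissible, the $(0,2)$-part of $\om_p^0$ on $X_x$ is $\dbar$-exact. Thus $\theta=\Pi_x\om_p^0$ equals $\Pi_xd\eta$ for a $1$-form $\eta$. Since $h^{0,1}(X_x)$ is constant, the Laplacians on $(0,1)$-forms have a uniform spectral gap. We may therefore assume that $\|\eta\|_{L^2_1}\leq C\|\theta\|_{L^2}$, with $C$ independent of $x$. As $\dbar^*\theta=0$,
\[
\|\theta\|^2=\langle\theta,(\Pi_x-\Pi_0)d\eta\rangle\leq C|x|\,\|\theta\|^2 .
\]
So $\theta=0$ when $x$ is small.
\end{proof}

\begin{proposition}\label{prop:slice}
For $q$ near $p_0$ there are $K$-invariant symplectic forms $\om_q\in\kappa'$ and smooth $K$-equivariant maps $\Phi_q$ from a fixed neighbourhood of $0\in V_1$ to $\cJ(\om_q)\times\cA$. They depend smoothly on $q$ and have the following properties.
\begin{enumerate}
\item If $(y+a,\kappa',\alpha')$ is admissible, then $\Phi_q(y)$ is the pull-back of $I_{y+a}$ by a bundle automorphism isotopic to the identity.
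\item Let $\mu_q(y)$ be the restriction of $\mu(\Phi_q(y))$ to $\fk$. If $\mu_q(y)=0$, then $\mu(\Phi_q(y))=0$.
\item The form $\Omega_q=\Phi_q^*\varpi_{\alpha'}$ is positive of type $(1,1)$ at $y=0$ when $q=p_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $(u,s)$, consider the symplectic form $\om_p^0-\frac12d(du\circ J_x)$ and the reduction $e^{s/2}H$. Let $\widehat J$ be the compatible almost complex structure obtained from $J_x$ by polar decomposition. Let $\widehat A$ be the connection on $e^{s/2}H$ whose horizontal spaces are $I_x$-invariant. If $p$ is admissible, the form is $\om_p^0+i\partial\dbar u$, and $(\widehat J,\widehat A)$ defines $I_x$.

Evaluate $\mathbf m$ on these data, and transport its second component to $i\ad H$ by $e^{-s/2}$. This gives a smooth equivariant map of $(p,u,s)$ between the H\"older spaces in the proof of Lemma \ref{lem:Q}. Its derivative in $(u,s)$ at $(p_0,0,0)$ is $Q$. By the implicit function theorem there is a unique small $(u_p,s_p)\in(\ker Q)^\perp$ for which $\mathbf m\in\ker Q$. It is equivariant, and smooth by elliptic regularity.

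Let $\om_p$ be the resulting symplectic form, so that $\om_q$ is its value at $y=0$. The difference $\om_p-\om_q$ has an explicit equivariant primitive, which vanishes at $y=0$. Apply Moser's method to the segment from $\om_q$ to $\om_p$. Lift the isotopy horizontally with the Chern connection of $H$, and compose with $e^{s_p/2}$. We obtain an automorphism that pulls $(\om_p,e^{s_p/2}H)$ back to $(\om_q,H)$. Define $\Phi_q(y)$ as the pull-back of $(\widehat J,\widehat A)$. Property (1) is clear.

If $\mu_q(y)=0$, then $\mathbf m\in\ker Q$ pairs to zero with the constants and with the transported pairs $(u_\xi,\sigma_\xi)$, $\xi\in\fk$. This pairing is a small perturbation of the $L^2$ product on the finite dimensional space $\ker Q$. Hence $\mathbf m=0$, which is (2).

For (3), differentiate $\Phi=\Phi_{p_0}$ at $0$ in a direction $y$. By Lemma \ref{lem:forms}, $\widehat J$ and $J_x$ agree to first order. By \eqref{eq:Izeta},
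\[
d\Phi(y)=\Psi(y)+\bI P\zeta_y,\qquad\Psi(y)=dI_0(y)+\LD_{W_y}I .
\]
Here $\zeta_y\in\Lie\tG$ corresponds to $(\dot u,\dot s)$, and $W_y$ is the horizontal field with $\iota_{W_y}\om=-2\Re\dot\gamma$. The map $\Psi$ is complex linear, and $\Psi(y)$ represents the class $y\in V$.

Since $\mu$ vanishes at the solution, $\operatorname{im}P$ is isotropic, and so it is orthogonal to $\bI\operatorname{im}P$. By Proposition \ref{prop:mm}, the operator $P^*P$ is identified with $Q$. By Lemma \ref{lem:Q} we can therefore write
\[
d\Phi(y)=\Psi^\perp(y)+P\zeta_0+\bI P\zeta_1,
\]
where $\Psi^\perp(y)$ is the component of $\Psi(y)$ orthogonal to $\operatorname{im}P\oplus\bI\operatorname{im}P$. The map $\Psi^\perp$ is complex linear. It is injective because $\Psi^\perp(y)$ still represents $y$.

The derivative of $\mathbf m$ along $y$ lies in $\ker Q$ and has mean zero. It is also orthogonal to $\fk$, by Proposition \ref{prop:mm}, since $P$ vanishes on $\fk$. So it is zero. This means that $\varpi_\alpha(P\zeta,d\Phi(y))=0$ for all $\zeta$, and taking $\zeta=\zeta_1$ gives $P\zeta_1=0$. Therefore $\Omega_{p_0}$ equals $(\Psi^\perp)^*\varpi_\alpha$ at the origin, which proves (3).
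\end{proof}

By Proposition \ref{prop:mm}, $\mu_q$ is an equivariant moment map for $\Omega_q$, and $\mu_q(0)=\chi_{\kappa',\alpha'}$.

\section{Deformation of solutions of the CKYM equations}\label{sec:local}

\subsection{The finite dimensional problem}

Polystability depends only on the $K^c$-orbit. Indeed, given $\xi\in\fk$, any element of $K^c$ can be written as $gk$, where $k\in K$ and $g$ lies in the parabolic subgroup on which $e^{it\xi}ge^{-it\xi}$ converges. The limits of $e^{it\xi}gkx$ and of $e^{it\Ad(k^{-1})\xi}x$ then exist together and lie in the same orbit.

The next result is a uniform version of \cite[Proposition 8]{Sz}. It allows a shift of the moment map, and the form need not be K\"ahler.

\begin{proposition}\label{prop:finite}
Let $W$ be a unitary representation of $K$ with flat K\"ahler form $\Omega_0$. There is $\epsilon>0$ with the following property. Let $\Omega$ be an invariant closed $2$-form on a ball $B_r\subset W$, with $|\Omega-\Omega_0|\leq\frac14$ in operator norm. Let $\mu$ be an equivariant moment map for $\Omega$, and suppose that $\chi=\mu(0)$ satisfies $|\chi|\leq\epsilon r^2$. If $y$ is $\chi$-polystable and $|y|\leq\epsilon r$, then $\mu$ has a zero in $K^cy\cap B_r$.
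\end{proposition}

\begin{proof}
Choose a point of $K^cy$ whose stabiliser in $\fk$ has the largest possible rank, and let $\ft$ be a maximal abelian subalgebra of this stabiliser. Let $\fm$ be the orthogonal complement of $\ft$ in its centraliser in $\fk$. Polystability gives $\chi|_\ft=0$.

Let $y_0\in K^cy$ be fixed by $\ft$, let $\xi\in\fm$ be non-zero, and put $y_t=e^{it\xi}y_0$. The function $|y_t|^2$ is a sum of real exponentials with positive coefficients. So it is log-convex, and either $y_t$ converges or $\frac d{dt}|y_t|^2\to+\infty$. If $y_t$ converges, the limit is fixed by $\ft\oplus\RR\xi$. It then lies outside $K^cy$, and $\chi(\xi)>0$. The function $f(t)=\langle\mu(y_t),\xi\rangle$ satisfies
\[
f'=\Omega(\xi y_t,i\xi y_t)\geq\tfrac34|\dot y_t|^2>0 .
\]

\emph{Step 1: a degree argument.} Suppose that $y_0\in B_r$ and that, for every non-zero $\xi\in\fm$, the function $f$ becomes positive at some $t>0$ with $y_t\in B_r$. For unit $\xi$ the set of such $t$ is an interval, and the condition is open in $(\xi,t)$. A partition of unity gives a continuous choice $T(\xi)$. The set $\{t\xi:|\xi|=1,\ 0\leq t\leq T(\xi)\}$ is a topological ball. On its boundary, the $\fm$-component of $\mu(e^{i\eta}y_0)$ pairs positively with $\eta$. By Brouwer's theorem, this component vanishes at some $y'=e^{i\eta}y_0\in B_r$. The point $y'$ is fixed by $\ft$, so $\mu(y')$ lies in $\ft\oplus\fm$ by equivariance. The $\ft$-component of $\mu$ is constant on the fixed subspace of $\ft$, where it equals $\chi|_\ft=0$. Hence $\mu(y')=0$.

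\emph{Step 2: the flat case.} Let $\mu_0$ be the moment map of $\Omega_0$ on $W$ with $\mu_0(0)=\chi$. Then
\[
f_0(t):=\langle\mu_0(y_t),\xi\rangle=\chi(\xi)+\tfrac14\tfrac d{dt}|y_t|^2
\]
is eventually positive. By Step 1 with $r=\infty$, we can choose $y_0$, still fixed by $\ft$, so that $\mu_0(y_0)=0$.

We claim that $y_0$ is small. Let $p_j$ be homogeneous generators of the $K^c$-invariant polynomials, of degrees $d_j>0$. The function $|\mu_0-\chi|^{1/2}+\sum|p_j|^{1/d_j}$ is homogeneous of degree one. It vanishes only at $0$, because a zero of $\mu_0-\chi$ minimises the norm on its orbit. Since $p_j(y_0)=p_j(y)$, we get $|y_0|\leq C(|\chi|^{1/2}+|y|)$. Choose $\epsilon$ so that this is at most $r/4$.

\emph{Step 3: the general case.} We check the hypothesis of Step 1 for $\mu$ and this $y_0$. If $y_t$ stays in $B_r$, then it converges and $f\to\chi(\xi)>0$. Otherwise, let $T$ be the first time at which $|y_T|=r$, and suppose that $f<0$ on $[0,T)$. Integrating $d\langle\mu-\mu_0,\xi\rangle$ along the segment from $0$ to $y_t$ gives $|f-f_0|\leq\frac r8|\dot y_t|$. As $f_0\geq0$ for $t\geq0$, we obtain $|f|\leq\frac r8|\dot y_t|$, and hence $f'\geq48f^2/r^2$. Integrating over $[0,T/2]$ gives $|f(T/2)|\leq r^2/(24T)$. Therefore
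\[
|y_T-y_{T/2}|^2\leq\frac T2\int_{T/2}^T|\dot y_t|^2dt\leq\frac{2T}3|f(T/2)|\leq\frac{r^2}{36}.
\]
But $|y_{T/2}|\leq(|y_0||y_T|)^{1/2}\leq r/2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Give $V_1$ the invariant Hermitian metric of Proposition \ref{prop:slice}(3), with flat form $\Omega_0$. Choose $r$ so that $|\Omega_q-\Omega_0|\leq\frac14$ on $B_r$ for all $q$ near $p_0$, and so that the results of Section \ref{sec:slice} apply for $y\in B_r$. Let $(x,\kappa',\alpha')$ be admissible, with $x=y+a$. Put $\chi=\chi_{\kappa',\alpha'}$, and assume that $|y|\leq\epsilon r$ and $|\chi|\leq\epsilon r^2$. The point $x$ is $\chi$-polystable exactly when $y$ is.

\smallskip
\emph{$(2)\Rightarrow(1)$.} Proposition \ref{prop:finite} gives a zero $y'=ke^{i\xi}y\in B_r$ of $\mu_q$, with $k\in K$ and $\xi\in\fk$. By convexity of the norm, $e^{it\xi}y$ stays in $B_r$ for $t\in[0,1]$. By Lemma \ref{lem:orbit} and the connectedness of $K$, there is an isomorphism $E_x\cong E_{y'+a}$ isotopic to the identity. In particular $(y'+a,\kappa',\alpha')$ is admissible. By Proposition \ref{prop:slice}, $\Phi_q(y')$ gives a solution on $(X_x,\kappa',E_x)$.

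\smallskip
\emph{$(1)\Rightarrow(2)$.} Suppose that $x_t=e^{it\xi}x$ converges to $x_\infty$. Then $|e^{it\xi}y|$ is non-increasing, the convergence is exponential, and $\xi$ fixes $x_\infty$. With $f_t$ as in Lemma \ref{lem:orbit}, the parameters $p_t=(x_t,\kappa',\alpha')$ are admissible. The pairs $f_t^*(\om^0_{p_t},H)$ form a regular degeneration of $(X_x,\kappa',E_x)$ to $E_{x_\infty}$. Its limiting velocity is $\LD_{I_{x_\infty}\xi}(\om^0_{p_\infty},H)$. By \eqref{eq:Izeta}, its weight is the value of $\langle\mu,\xi\rangle$ on the $\xi$-invariant limit, which is $\chi(\xi)$.

Proposition \ref{prop:degen} gives $\chi(\xi)\geq0$. If equality holds, it gives $E_{x_\infty}\cong E_x$. By Lemma \ref{lem:aut}, the orbits of $x$ and $x_\infty$ then have the same dimension. Since $x_\infty$ lies in the closure of $K^cx$, it lies in $K^cx$.

\smallskip
\emph{$(1)\Rightarrow(3)$.} This is Theorem \ref{thm:K}.

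\smallskip
\emph{$(3)\Rightarrow(2)$.} Suppose that $\xi$ violates Definition \ref{def:poly}. In a maximal abelian subalgebra of $\fk$ containing $\xi$, the elements for which the limit exists form a rational polyhedral cone. The limit is constant on the relative interior of each face. If $\chi$ is negative somewhere on the cone, it is negative at a rational point. Otherwise $\chi$ vanishes on the smallest face containing $\xi$. In both cases we may assume that $\xi$ generates a circle action of period $2\pi$.

Then $x(\tau)=e^{-i\xi\log\tau}x$ is holomorphic on a disc $D$ containing $1$. It defines a smooth family $\cE\to\cX\to D$ with a holomorphic circle action and central fibre $E_{x_\infty}$. Over $D\setminus\{0\}$ the complexified action trivialises the family, so it extends to a $\CC^*$-equivariant family over $\CC$.

It remains to polarise $\cX$. Let $N$ be such that $L'^N$ is a line bundle. Over $D$, the sheaf of fibrewise cohomology groups $H^2(\cX_\tau,\cO)$ is locally free, and the image of $\kappa'$ vanishes in every fibre. So the image of $\kappa'$ in $H^2(\cX|_D,\cO)$ is zero, and $N\kappa'$ is represented by a closed real $(1,1)$-form on $\cX|_D$. After averaging, this form is circle invariant. Up to the factor $2\pi$, it is the curvature of a unitary connection on the smooth pull-back of $L'^N$. Twisting by a flat connection, we may assume that the induced holomorphic structure over $\tau=1$ is that of $L'^N$.

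The circle action is Hamiltonian for this form, because it is so on the central fibre (Section \ref{subsec:kuranishi}), which is a deformation retract. Normalise the Hamiltonian to vanish at a fixed point. The action then lifts to a circle action preserving the connection. This gives an equivariant line bundle $\cL^N$, which extends over $\CC$. It is relatively ample, because $\kappa'$ is K\"ahler on every fibre.

We have constructed a test configuration for $(X_x,L',E_x)$ with smooth central fibre. Its invariant $\DF_{\alpha'}$ is $2\pi$ times the weight of the associated regular degeneration. As above, this is a positive multiple of $\chi(\xi)$. Either it is negative, or it is zero and $x_\infty\notin K^cx$. In the second case $E_{x_\infty}\not\cong E_x$ by Lemma \ref{lem:aut}. So (3) fails. \qed

\begin{remark}
The radius $r$ can be taken arbitrarily small. By Theorem \ref{thm:unique}, every solution on $(X_x,\kappa',E_x)$ is therefore close to the original one, up to a smooth bundle automorphism, when $(x,\kappa',\alpha')$ is close to $(0,\kappa,\alpha)$.
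\end{remark}

\begin{remark}
In \cite{GT} the slice lies in $\cJ\times\cA$, and $V$ is replaced by a polarised variant $H^1(X,L_\om^*)$. The proof of $(1)\Rightarrow(2)$ applies equally to that slice, which is holomorphic and equivariant, with the constant family of forms $\om$. Only the step $y=0$ in Lemma \ref{lem:aut} changes. There $\LD_{\zeta''}I$ is tangent to $\cJ\times\cA$ and $a_0(\zeta'')=0$, so $\zeta''\in\Lie\tG+I\Lie\tG$. The slice is orthogonal to the action of such fields, and hence $y=0$. Thus the converse of \cite[Theorem 1]{GT} also holds in its original formulation.
\end{remark}

\section{An example}\label{sec:ex}

Let $X=\PP^1\times\PP^1$ and $\kappa=c_1(\cO(1,1))$, and let $E$ be the $SL_2$-bundle $\cO(1,-1)\oplus\cO(-1,1)$. The homogeneous metrics solve \eqref{eq:CKYM} for every $\alpha>0$. As in \cite[\S6.1]{GT}, the deformations are unobstructed and
\[
V=H^1(X,\cO(2,-2))\oplus H^1(X,\cO(-2,2)).
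\]
Each summand is a space of binary quadrics. The group $K^c$ is a finite quotient of $\CC^*\times SL_2\times SL_2$, acting by $(x_1,x_2)\mapsto(\tau^2g_1x_1,\tau^{-2}g_2x_2)$. Call a quadric \emph{regular} if it has two distinct zeros. Regular quadrics have closed $SL_2$-orbits, and all others are contracted to $0$ by a one-parameter subgroup.

Let $e$ be the $\kappa'$-degree of $\cO(1,-1)$. The character $\chi_{\kappa',\alpha'}$ vanishes on the semisimple factors. On the generator of $\CC^*$ it is a non-zero multiple of $\alpha'e$, by \eqref{eq:first}. Its sign is fixed by the fact that a solution rules out line subbundles of positive degree. For small $(x_1,x_2)$ and $(\kappa',\alpha')$ near $(\kappa,\alpha)$, Theorem \ref{thm:local} shows that a solution exists exactly in the following cases:
\begin{itemize}
\item $e=0$, and $x_1,x_2$ are both regular or both zero;
\item $e<0$, $x_1$ is regular, and $x_2$ is regular or zero;
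\item $e>0$, $x_2$ is regular, and $x_1$ is regular or zero.
\end{itemize}
Existence in the first case, for $(\kappa',\alpha')=(\kappa,\alpha)$, is due to \cite{GT}. The second case includes the extensions
\[
0\to\cO(1,-1)\to E'\to\cO(-1,1)\to0
\]
with regular extension class. These carry no solution in the class $\kappa$, and they acquire one as soon as $\kappa'$ moves into the chamber $e<0$.

\end{document}
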